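\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vr}{\varrho}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title{Global smooth solutions\\ to three-dimensional compressible Navier--Stokes equations\\ with strong transport noise}
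\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the barotropic compressible Navier--Stokes equations on the three-dimensional torus, with an energy-preserving transport noise made of finitely many fixed Fourier modes. Without the noise, smooth solutions can implode in finite time. We prove that, for arbitrarily large smooth data with positive density, the solution is global and smooth with probability close to one once the noise is strong enough. The viscosity coefficients are required to satisfy $-\mu\le\lambda<7\mu$.
\end{abstract}

\section{Introduction}

We consider a viscous gas in $\T^3=(\mathbb R/2\pi\mathbb Z)^3$ which is stirred by a random incompressible flow. Its density $\vr=\vr(t,x)$ and velocity $u=u(t,x)$ solve
\begin{equation}\label{sys}
\left\{
\begin{aligned}
\dd\vr+\Div(\vr u)\,\dd t&=\sqrt\kappa\sum_j\Div(\vr\,\sigma_j)\circ\dd W_j,\\
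\dd(\vr u)+\big[\Div(\vr u\otimes u)-Lu+\nabla p\big]\dd t&=\sqrt\kappa\sum_j\Div(\vr u\otimes\sigma_j)\circ\dd W_j .
\end{aligned}\right.
\end{equation}
Here $p=p(\vr)$ is the pressure and $L=\mu\Delta+(\mu+\lambda)\nabla\Div$ is the Lam\'e operator. The $\sigma_j$ are smooth divergence-free fields, the $W_j$ are independent Brownian motions, $\circ$ denotes Stratonovich integration, and $\kappa$ is the intensity of the noise. The noise only rearranges the values of $(\vr,u)$ in space, so it neither supplies nor removes energy. Our aim is to show that it nevertheless prevents the formation of singularities.

For $\kappa=0$ singularities do occur. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed smooth solutions whose density becomes infinite in finite time. Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} did so for a diatomic gas with density bounded below, and Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} on a torus. The classical global existence theorems of Matsumura and Nishida \cite{MN} and of Huang, Li and Xin \cite{HLX} need small data or small energy. Sun, Wang and Zhang \cite{SWZ} showed that, for $\lambda<7\mu$, a solution stays smooth as long as its density stays bounded.

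For $\kappa>0$, weak solutions of \eqref{sys} were studied by Breit, Feireisl, Hofmanov\'a and Zatorska \cite{BFHZ}, and for space-dependent Brownian noise by Breit, Feireisl, Hofmanov\'a and Mucha \cite{BFHM}. Local strong solutions of a related free boundary problem are constructed in \cite{DHZ}.

\medskip
Transport noise is known to delay or suppress blow-up in several parabolic equations. Flandoli and Luo \cite{FL} proved this for the vorticity form of the incompressible Navier--Stokes equations. Flandoli, Galeati and Luo \cite{FGL} treated a class of semilinear equations, and Agresti \cite{Ag1,Ag2} treated reaction--diffusion systems and hyperviscous fluids. A deterministic counterpart for chemotaxis is due to Kiselev and Xu \cite{KX}. In these works the quantity that may blow up is subject to a diffusion, which the stirring amplifies. The density in \eqref{sys} is not. The noise leaves all its Lebesgue norms unchanged and stretches its gradient. As far as we know, it has been open whether transport noise can prevent the implosion of a compressible fluid.

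\medskip
We show that it can. The noise consists of $36$ fixed modes and only its intensity depends on the size of the data. If $\kappa$ is large, then with probability at least $1-C\kappa^{-\delta}$ the solution is smooth for all times and converges exponentially to a constant state.

Our starting point is the paper of Brze\'zniak, Dhariwal and Zatorska \cite{BDZ}. For a degenerate viscosity and a random body force, they showed that the estimate of Mellet and Vasseur \cite{MV} survives the noise when the stress is given by the full velocity gradient. This gives the velocity more integrability than the energy does, and they use it to obtain compactness of weak solutions. We use the same estimate to obtain regularity. We work with the functionals
\begin{align*}
&\int\Big(\frac12\vr|u|^2+H(\vr)\Big)&&\text{the energy,}\\
&\int\vr|u|^q,\quad q>3,&&\text{the Mellet--Vasseur energy,}\\
&\|f-\bar f\|_{H^{-1}}^2&&\text{the mixing norm of a transported quantity }f,
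\end{align*}
where $\bar f$ is the mean of $f$. The second one is not affected by transport noise, and for $q>3$ it is subcritical for the parabolic scaling. It remains dissipative when $L$ is close enough to the Laplacian. For constant viscosities this computation goes back to Hoff \cite{Hoff}, and the threshold $\lambda<7\mu$ is that of \cite{SWZ}.

As in \cite{Hoff,SWZ}, we remove the pressure from the velocity. With $\nu=2\mu+\lambda$ we introduce the auxiliary functions
\begin{equation}\label{aux}
m=\vr u,\qquad U=\nu^{-1}\nabla\Delta^{-1}(p-\bar p),\qquad z=u-U,\qquad F=\nu\Div z .
\end{equation}
Then $Lz=Lu-\nabla p$ and $\nu\Div u=p-\bar p+F$. So the density stays bounded if $\int_0^\infty\|F\|_\infty\,\dd t$ is small. There are two stages. Up to time $\kappa^{-1+\delta}$, the Mellet--Vasseur energy bounds $\nabla z$ by a power of $\kappa$ smaller than $\kappa^{1-\delta}$, which is too little to compress the gas. After that time, mixing has made $u$ and $U$ so small in $L^2$ that $\nabla z$ is small in $L^\infty$, although the density still has oscillations of order one.

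The main difficulty is that the density is mixed to extremely fine scales, so its regularity must not enter the constants. Hoff's estimates of the material derivative are designed for this, but they differentiate the equation in time, which the noise does not allow. We instead freeze the density in Lagrangian coordinates on very short time intervals (compare \cite{Dan}), and use estimates for the Lam\'e semigroup which need only upper and lower bounds on the density (compare \cite{Xu}). The decay of negative Sobolev norms under random transport is known in several forms, see \cite{CDG,LTZ,BFP,ACF}. We give a short proof of the version we need.

The paper is organised as follows. Section \ref{sec-main} contains the assumptions and the main result. In Section \ref{sec-apriori} we derive the estimates which hold while the density is bounded above and below. In Section \ref{sec-proof} we show that these bounds persist, and prove the theorem. The appendices contain the semigroup estimates and the facts about stochastic flows and local solutions.

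\section{The main result}\label{sec-main}

Integrals are taken over $\T^3$ with the normalised Lebesgue measure. We write $\|\cdot\|_a$ for the $L^a$ norm and $[\cdot]_\alpha$ for the H\"older seminorm.

\begin{assumption}\label{ass-fluid}
We have $\mu>0$ and $-\mu\le\lambda<7\mu$. The pressure satisfies $p\in C^\infty(0,\infty)$ and $p'>0$.
\end{assumption}

\begin{assumption}\label{ass-noise}
Let $\mathbb K$ consist of the nine vectors $e_1,e_2,e_3$ and $e_i\pm e_j$, $i<j$. For $k\in\mathbb K$ let $e_k^1,e_k^2$ be an orthonormal basis of $k^\perp$. The $\sigma_j$ are the $36$ fields
\[
e_k^i\cos(k\cdot x),\qquad e_k^i\sin(k\cdot x),\qquad k\in\mathbb K,\quad i=1,2.
\]
\end{assumption}

\begin{assumption}\label{ass-data}
The initial data $\vr_0,u_0$ are smooth and deterministic, and for some $R\ge1$
\[
R^{-1}\le\vr_0\le R,\qquad\|\nabla\vr_0\|_\infty+\|u_0\|_\infty\le R .
\]
\end{assumption}

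We fix a stochastic basis which satisfies the usual conditions and carries the $W_j$.

\begin{definition}[Smooth solution]
A smooth solution consists of a stopping time $T^*>0$ and an adapted process $(\vr,u)$ on $[0,T^*)$ such that
\begin{itemize}
\item[(i)] $(\vr,u)$ is continuous with values in every Sobolev space $H^n$, and $\vr>0$;
\item[(ii)] $(\vr,u)(0)=(\vr_0,u_0)$, and \eqref{sys} holds in the time-integrated sense.
\end{itemize}
It is maximal if it has no proper extension.
\end{definition}

The local theory is standard, and we recall it in Appendix \ref{app-stoch}.

\begin{proposition}\label{prop-local}
There is a unique maximal smooth solution. Almost surely on $\{T^*<\infty\}$, for every $\alpha\in(0,1)$,
\[
\limsup_{t\uparrow T^*}\big(\|1/\vr\|_\infty+\|\vr\|_{C^\alpha}+\|u\|_{W^{1,\infty}}\big)=\infty .
\]
\end{proposition}

\begin{theorem}\label{thm}
Let Assumptions \ref{ass-fluid}--\ref{ass-data} hold. There are $\delta>0$, depending only on $\lambda/\mu$, and $\kappa_0,c,C>0$, depending only on $\mu,\lambda,p,R$, such that for every $\kappa\ge\kappa_0$ the following hold with probability at least $1-C\kappa^{-\delta}$.
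\begin{itemize}
\item[(i)] The maximal smooth solution is global, that is, $T^*=\infty$.
\item[(ii)] $(2R)^{-1}\le\vr\le2R$ on $[0,\infty)\times\T^3$.
\item[(iii)] With $u_\infty=\overline{\vr_0u_0}/\bar\vr_0$,
\[
\|\vr(t)-\bar\vr_0\|_\infty+\|u(t)-u_\infty\|_\infty\le Ce^{-ct},\qquad t\ge1 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Assumption \ref{ass-fluid} allows every law $p=a\vr^\gamma$ with $a,\gamma>0$. It allows the Stokes relation $3\lambda+2\mu=0$, and also $L=\mu\Delta$. After rescaling the torus, the theorem therefore applies to the data which implode in \cite{CGSS} when $\kappa=0$.
\end{remark}

\begin{remark}
We do not treat $\lambda\ge7\mu$ or data with vacuum. We do not claim that blow-up has probability zero, or that higher derivatives stay bounded as $t\to\infty$.
\end{remark}

\section{A priori estimates}\label{sec-apriori}

From now on $c,C$ denote positive constants depending only on $\mu,\lambda,p,R$. They never depend on $\kappa$, which is assumed to be larger than such a constant. Let
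\[
T_1=T^*\wedge\inf\big\{t<T^*:\ \vr(t,x)\notin\big((2R)^{-1},2R\big)\text{ for some }x\big\}.
\]
All estimates in Sections \ref{sec-apriori} and \ref{sec-proof} are for $t<T_1$.

We put $\cL_j=\sqrt\kappa\,\sigma_j\cdot\nabla$ and sum over repeated indices $j$. With the notation \eqref{aux}, the Stratonovich chain rule gives, for every smooth function $g$,
\begin{align}
\dd g(\vr)&=\phi_g\,\dd t+\cL_jg(\vr)\circ\dd W_j,\qquad \phi_g=-\Div(g(\vr)u)-\big(\vr g'(\vr)-g(\vr)\big)\Div u,\label{eq-g}\\
\dd u&=\big(-u\cdot\nabla u+\vr^{-1}Lz\big)\dd t+\cL_ju\circ\dd W_j,\label{eq-u}\\
\dd m&=\big(Lz-\Div(m\otimes u)\big)\dd t+\cL_jm\circ\dd W_j.\label{eq-m}
\end{align}
Since $\int\cL_jf=0$ for every $f$, the noise does not contribute to the differential of the integral of a function of $(\vr,u)$. By the Calder\'on--Zygmund and Sobolev inequalities,
\begin{equation}\label{CZ}
\|\nabla U\|_a\le C_a\|p-\bar p\|_a\le C_a\quad(1<a<\infty),\qquad\|U\|_\infty\le C .
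\end{equation}

\subsection{Conservation of mass and momentum}

The means $\bar\vr$ and $\bar m$ are constant in time. We may assume that $\bar m=0$. Indeed, the pair $\vr(t,x+tu_\infty)$, $u(t,x+tu_\infty)-u_\infty$ solves \eqref{sys} with the fields $\sigma_j(x+tu_\infty)$. This amounts to rotating each cosine--sine pair of increments $\dd W_j$ by a deterministic angle, which produces new independent Brownian motions. The bound on $u_0$ at most doubles, which affects only the constants.

From $\int\vr u=0$ we obtain the Poincar\'e inequality
\begin{equation}\label{poinc}
\|u\|_a\le C\|\nabla u\|_a,\qquad 1\le a\le\infty .
\end{equation}

\subsection{The energy equality}

Define $H$ by $H''(\vr)=p'(\vr)/\vr$ and $H(\bar\vr)=H'(\bar\vr)=0$. Let $\cE=\int\big(\frac12\vr|u|^2+H(\vr)\big)$.

\begin{lemma}\label{lem-energy}
The energy $\cE$ is comparable to $\|u\|_2^2+\|p-\bar p\|_2^2$. Moreover $\cE\le C$ and
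\begin{equation}\label{en}
\frac{\dd}{\dd t}\cE\le-c\,\cE+C\|\nabla z\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-energy}]
On $[(2R)^{-1},2R]$ the function $H$ is comparable to $(\vr-\bar\vr)^2$ and $p$ is bi-Lipschitz. In particular the variances of $\vr$ and $p(\vr)$ are comparable, which gives the first claim. By \eqref{eq-g} and \eqref{eq-u},
\[
\frac{\dd}{\dd t}\cE=\int u\cdot Lu\le-\mu\|\nabla u\|_2^2 ,
\]
so $\cE\le\cE(0)\le C$. Finally $p-\bar p=\nu\Div u-F$ and \eqref{poinc} give $\cE\le C\|\nabla u\|_2^2+C\|\nabla z\|_2^2$. This proves \eqref{en}.
\end{proof}

\subsection{The Mellet--Vasseur estimate}

Since $\mu+\lambda<8\mu$, we can fix $q\in(3,4]$ such that
\begin{equation}\label{q}
4(q-1)\mu>(q-2)^2(\mu+\lambda).
\end{equation}
We define $\delta\in(0,\frac1{32}]$ by
\begin{equation}\label{delta}
\frac12+\frac3{2q}=1-4\delta .
\end{equation}

\begin{lemma}\label{lem-MV}
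We have $\|u(t)\|_q\le C$ for all $t<T_1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-MV}]
By \eqref{eq-g} and \eqref{eq-u},
\[
\frac1q\frac{\dd}{\dd t}\int\vr|u|^q=\int|u|^{q-2}u\cdot Lu+\int(p-\bar p)\Div(|u|^{q-2}u).
\]
We integrate by parts and complete the square in $\Div u$, using $\mu+\lambda\ge0$:
\begin{align*}
-\int|u|^{q-2}u\cdot Lu
&=\int|u|^{q-2}\Big[\mu|\nabla u|^2+\mu(q-2)\big|\nabla|u|\big|^2\\
&\qquad\qquad+(\mu+\lambda)\Div u\Big(\Div u+(q-2)\frac u{|u|}\cdot\nabla|u|\Big)\Big]\\
&\ge\int|u|^{q-2}\Big[\mu|\nabla u|^2+\Big(\mu(q-2)-\frac{(\mu+\lambda)(q-2)^2}4\Big)\big|\nabla|u|\big|^2\Big].
\end{align*}
By \eqref{q} and $|\nabla|u||\le|\nabla u|$, this is at least $cI$, where $I=\int|u|^{q-2}|\nabla u|^2$. The pressure term is at most $\frac c2I+C\int|u|^{q-2}$. The Poincar\'e inequality for $|u|^{q/2}$ gives $\int|u|^q\le CI+C(\int|u|^{q/2})^2$. As $q\le4$, both $\int|u|^{q-2}$ and $\int|u|^{q/2}$ are bounded by Lemma \ref{lem-energy}. Hence
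\[
\frac{\dd}{\dd t}\int\vr|u|^q+c\int\vr|u|^q\le C.\qedhere
\]
\end{proof}

\subsection{The mixing estimate}

For a continuous semimartingale $X$ on $[0,T_1)$ we write $\dd X\preceq Y\,\dd t$ if the It\^o drift of $X$ is at most $Y$. Given $\Lambda\ge1$, let
\[
w(l)=\frac1{\Lambda+|l|^2},\qquad\|f\|_*^2=\sum_{l\in\mathbb Z^3\setminus\{0\}}w(l)|\hat f_l|^2 .
\]
Thus $\|f\|_*$ is comparable to $\|f-\bar f\|_{H^{-1}}$.

\begin{lemma}\label{lem-mix}
There is an absolute constant $\Lambda$ such that every smooth scalar or vector process with $\dd f=\phi\,\dd t+\cL_jf\circ\dd W_j$ satisfies
\[
\dd\|f\|_*^2\preceq\big(-c\kappa\|f\|_*^2+C\kappa^{-1}\|\phi\|_*^2\big)\dd t .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-mix}]
By It\^o's formula the drift is
\[
2\langle f,\phi\rangle_*+\sum_j\big(\langle f,\cL_j^2f\rangle_*+\|\cL_jf\|_*^2\big).
\]
Consider the pair $e\cos(k\cdot x)$, $e\sin(k\cdot x)$ with $e\perp k$, and put $\psi=e\cdot\nabla f$. The two operators $\cL_j^2$ add up to $\kappa(e\cdot\nabla)^2$. The two terms $\|\cL_jf\|_*^2$ add up to $\frac\kappa2\sum_\pm\|e^{\pm ik\cdot x}\psi\|_*^2$. Note that $\hat\psi_0=\hat\psi_{\pm k}=0$. Therefore the sum over $j$ equals $\kappa\sum_{l\ne0}S(l)|\hat f_l|^2$, where
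\[
S(l)=\sum_{k\in\mathbb K}\Big(|l|^2-\frac{(k\cdot l)^2}{|k|^2}\Big)\Big(\frac{w(l+k)+w(l-k)}2-w(l)\Big).
\]
Since $|\nabla^4w|\le Cw^3$, the last bracket is $-|k|^2w^2+4(k\cdot l)^2w^3+O(w^3)$, with $w=w(l)$ and uniformly in $\Lambda\ge1$. A direct computation gives
\[
\sum_{k\in\mathbb K}|k|^2=15,\qquad\sum_{k\in\mathbb K}(k\cdot l)^2=5|l|^2,\qquad\sum_{k\in\mathbb K}\frac{(k\cdot l)^4}{|k|^2}=3|l|^4 .
\]
Hence
\[
S(l)=-10|l|^2w^2+8|l|^4w^3+O(|l|^2w^3)\le-\big(2-C\Lambda^{-1}\big)|l|^2w^2 .
\]
We fix $\Lambda\ge C$. Then $S(l)\le-w(l)/(\Lambda+1)$ for $l\ne0$, and Young's inequality concludes the proof.
\end{proof}

\subsection{Uniform estimates}

We now combine mixing with viscous dissipation. The functions $g_1=\vr p'(\vr)-p(\vr)$ and $g_2=p\,g_1$ appear in the equation for the pressure, and they are mixed as well. Put
\[
N_p=\|p\|_*,\qquad N_m=\|m\|_*,\qquad N_g^2=\|g_1\|_*^2+\|g_2\|_*^2,\qquad D=\|\nabla z\|_2 .
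\]
Note that $N_p$ is comparable to $\|U\|_2$.

\begin{lemma}\label{lem-lyap}
There are constants $a_1,a_2,a_3>0$, independent of $\kappa$, such that
\[
\cY=\int\vr|z|^2+a_1\kappa N_m^2+a_2N_p^2+a_3\kappa^{-2}N_g^2
\]
satisfies
\begin{equation}\label{Y}
\dd\cY\preceq\big(-c\kappa\cY-cD^2+C\kappa^{-3}\cE\big)\dd t .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-lyap}]
\textbf{Step 1. The mixed quantities.}
Since $\int\vr z=-\int\vr U$, we have
\begin{equation}\label{z6}
\|z\|_6\le C(D+N_p),\qquad\|u\|_2\le\|z\|_2+CN_p .
\end{equation}
In \eqref{eq-g} with $g=p$ we write $\nu g_1\Div u=g_2-\bar p\,g_1+g_1F$. This gives
\begin{equation}\label{phip}
\|\phi_p\|_*\le C(D+N_p+N_g).
\end{equation}
For $g_1$ and $g_2$ we use only $\|\phi_{g_i}\|_*\le C\|\nabla u\|_2\le C(D+\cE^{1/2})$.

By Lemma \ref{lem-MV} and \eqref{CZ} we have $\|z\|_3\le C$. Therefore
\[
\|u\|_4^2\le2\|z\|_3\|z\|_6+2\|U\|_\infty\|U\|_2\le C(D+N_p),
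\]
and the $\dd t$ term in \eqref{eq-m} is bounded in $\|\cdot\|_*$ by $C(D+N_p)$. For large $\kappa$, Lemma \ref{lem-mix} now yields
\begin{align}
\dd N_p^2&\preceq\big(-c\kappa N_p^2+C\kappa^{-1}(D^2+N_g^2)\big)\dd t,\label{Np}\\
\dd N_g^2&\preceq\big(-c\kappa N_g^2+C\kappa^{-1}(D^2+\cE)\big)\dd t,\label{Ng}\\
\dd(\kappa N_m^2)&\preceq\big(-c\kappa^2N_m^2+C(D^2+N_p^2)\big)\dd t.\label{Nm}
\end{align}

\textbf{Step 2. The energy of $z$.}
Write $U=\cB p$. The symbol of $\cB$ is $B(l)=-il/(\nu|l|^2)$ for $l\neq0$, and $B(0)=0$. Let $\cC_j=[\cB,\cL_j]$. We claim that
\begin{equation}\label{comm}
\|\cC_jp\|_2\le C\sqrt\kappa\,N_p,\qquad\|[\cC_j,\cL_j]p\|_2\le C\kappa N_p .
\end{equation}
Indeed, let $\sigma_j$ have wave vector $k$ and direction $e\perp k$. Then $\cC_j$ is a combination of frequency shifts, multiplied by $\sqrt\kappa\,(e\cdot l)$ times first differences of $B$. Likewise $[\cC_j,\cL_j]$ involves $\kappa(e\cdot l)^2$ times second differences of $B$. Apart from the powers of $\kappa$, both multipliers are $O(|l|^{-1})$, and they vanish at $l=0$. This proves \eqref{comm}.

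From \eqref{eq-g} and \eqref{eq-u},
\[
\dd z=\big(-u\cdot\nabla z+\vr^{-1}Lz-u\cdot\nabla U-\cB\phi_p\big)\dd t+(\cL_jz-\cC_jp)\circ\dd W_j .
\]
Consequently
\[
\dd\int\vr|z|^2=2\int\big(z\cdot Lz-\vr z\cdot(u\cdot\nabla U+\cB\phi_p)\big)\dd t-2\Big(\int\vr z\cdot\cC_jp\Big)\circ\dd W_j .
\]
The noise coefficient of $\vr z$ is $\cL_j(\vr z)-\vr\,\cC_jp$, and $\cL_j$ is antisymmetric. So the It\^o correction of the last term is
\[
\sum_j\int\vr\big(|\cC_jp|^2-z\cdot[\cC_j,\cL_j]p\big)\le C\kappa N_p\big(N_p+\|z\|_2\big).
\]
The other terms satisfy $\int z\cdot Lz\le-\mu D^2$ and
\[
\Big|\int\vr z\cdot(u\cdot\nabla U+\cB\phi_p)\Big|\le C\|z\|_6\|u\|_2\|\nabla U\|_3+C\|z\|_2\|\phi_p\|_* .
\]
By \eqref{CZ}, \eqref{z6}, \eqref{phip} and Young's inequality, for every $\varepsilon\in(0,1)$,
\begin{equation}\label{zen}
\dd\int\vr|z|^2\preceq\big(-\mu D^2+(C+\varepsilon\kappa)\|z\|_2^2+C_\varepsilon(\kappa N_p^2+\kappa^{-1}N_g^2)\big)\dd t .
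\end{equation}

\textbf{Step 3. Conclusion.}
As $m$ has mean zero,
\[
\int\vr|z|^2=\int m\cdot z-\int\vr U\cdot z\le CN_mD+CN_p\|z\|_2 .
\]
Hence
\begin{equation}\label{enh}
\kappa\|z\|_2^2\le C\big(\kappa^2N_m^2+D^2+\kappa N_p^2\big).
\end{equation}
Let $\cY_1=\int\vr|z|^2+a_1\kappa N_m^2$. We choose $a_1$ so small that $a_1$ times \eqref{Nm} contributes at most $\mu D^2/4$. By \eqref{enh}, the quantity $\frac\mu4D^2+\frac12a_1c\kappa^2N_m^2$ is then at least $c'\kappa\|z\|_2^2-C\kappa N_p^2$, for some $c'\in(0,1)$. We take $\varepsilon=c'/4$ in \eqref{zen}. For large $\kappa$ we obtain
\[
\dd\cY_1\preceq\big(-c\kappa\cY_1-\tfrac\mu2D^2+C\kappa N_p^2+C\kappa^{-1}N_g^2\big)\dd t .
\]
We absorb $\kappa N_p^2$ by adding $a_2$ times \eqref{Np}, with $a_2$ large. We then absorb $\kappa^{-1}N_g^2$ by adding $a_3\kappa^{-2}$ times \eqref{Ng}, with $a_3$ large. The added multiples of $D^2$ are $O(\kappa^{-1})$, so \eqref{Y} follows.
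\end{proof}

\begin{corollary}\label{cor-small}
Let $t_1=\kappa^{-1+\delta}$. There are a constant $c_0>0$ and an event $\Omega_1$ of probability at least $1-C\kappa^{-\delta}$ on which, for $t_1\le t<T_1$,
\begin{equation}\label{small}
\|u\|_2^2+\|U\|_2^2\le C\kappa^{-3+\delta}e^{-c_0t},\qquad\|p-\bar p\|_2^2\le C\kappa^\delta e^{-c_0t}.
\end{equation}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor-small}]
A nonnegative process on $[0,T_1)$ with nonpositive drift, set equal to zero from time $T_1$ on, is a supermartingale. This follows by localisation and Fatou's lemma.

We apply this on $[0,t_1]$ to $e^{c\kappa t}\cY+C\kappa^{-3}\int_t^{t_1}e^{c\kappa s}\dd s$, using \eqref{Y}, $\cE\le C$ and $\cY(0)\le C\kappa$. It gives
\[
\mathbb E\big[\cY(t_1)\mathbf 1_{t_1<T_1}\big]\le C\kappa e^{-c\kappa^\delta}+C\kappa^{-4}.
\]
Let $\cZ=\cY+a_4\kappa^{-3}\cE$. If $a_4$ is a large constant and $\kappa$ is large, \eqref{en} and \eqref{Y} give $\dd\cZ\preceq-c_0\cZ\,\dd t$. So $e^{c_0t}\cZ(t)\mathbf 1_{t<T_1}$ is a supermartingale, and its mean at time $t_1$ is at most $C\kappa^{-3}$. By the maximal inequality it stays below $\kappa^{-3+\delta}$ on $[t_1,\infty)$, outside an event of probability at most $C\kappa^{-\delta}$. This implies \eqref{small}.
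\end{proof}

\section{Regularity of solutions and the proof of Theorem \ref{thm}}\label{sec-proof}

We fix the exponents
\[
\alpha=\frac\delta{20},\qquad Q=\frac{60}\delta,\qquad c_1=\frac{c_0}Q,
\]
and the functions
\[
K(t)=\kappa(1+t),\qquad\tau_0(t)=K(t)^{-1-\delta},\qquad\tau(t)=\min\{t/2,\tau_0(t)\}.
\]
We will show that $\|\nabla z(t)\|_{C^\alpha}$ stays below
\[
h(t)=\tau(t)^{-1+3\delta}e^{-\kappa(t-2t_1)_+}+\kappa^{-\delta/20}e^{-c_1t}.
\]
For $s\in[t-\tau(t),t]$ we have $\tau(s)\ge\tau(t)/2$ and $\kappa(t-s)\le1$. Hence
\begin{equation}\label{hloc}
h(s)\le Ch(t)\le C\tau(t)^{-1+3\delta}.
\end{equation}
Moreover $\tau^{-1+3\delta}\le Ct^{-1+3\delta}+K^{1-2\delta}$. So the integral of the first term of $h$ against $e^{c_1t/2}$ is at most $C(t_1^{3\delta}+t_1\kappa^{1-2\delta})\le C\kappa^{-\delta}$, and
\begin{equation}\label{hint}
\int_0^\infty e^{c_1t/2}h(t)\,\dd t\le C\kappa^{-\delta/20}.
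\end{equation}

\subsection{Lagrangian coordinates}

Let $\Phi_{0,t}$ be the flow of $\dd X=-\sqrt\kappa\,\sigma_j(X)\circ\dd W_j$. It consists of smooth volume-preserving diffeomorphisms. For arbitrary $s,s'\ge0$ put $\Phi_{s,s'}=\Phi_{0,s'}\circ\Phi_{0,s}^{-1}$. By Lemma \ref{lem-flow} there is an event $\Omega_2$ of probability at least $1-C\kappa^{-1}$ on which
\begin{equation}\label{flow}
\|\nabla\Phi_{s,s'}-I\|_{C^1}\le K(t)^{\delta/8}(\kappa|s-s'|)^{1/3}\qquad\text{whenever }s,s'\le t\text{ and }\kappa|s-s'|\le1 .
\end{equation}
We now fix an outcome in $\Omega_1\cap\Omega_2$. The rest of the argument is deterministic.

The fluid particles move along $\Psi_{s,s'}=\Phi_{s,s'}\circ Y_{s,s'}$. Here $s'\mapsto Y_{s,s'}$ is the flow, starting from the identity at time $s$, of the field
\[
b_s(s')=(\nabla\Phi_{s,s'})^{-1}\,u(s')\circ\Phi_{s,s'} .
\]
The maps $\Psi_{s,s'}$ have the flow property. By \eqref{pull} in Appendix \ref{app-stoch}, $\vr(s')\circ\Psi_{s,s'}$ and $u(s')\circ\Psi_{s,s'}$ are $C^1$ in $s'$. They satisfy the usual Lagrangian equations
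\begin{equation}\label{lag}
\begin{gathered}
\nu\,\partial_{s'}(\log\vr\circ\Psi)=-(p-\bar p+F)\circ\Psi,\qquad(\vr\circ\Psi)\det\nabla\Psi=\vr(s),\\
\partial_{s'}(u\circ\Psi)=\big(\vr^{-1}(Lu-\nabla p)\big)\circ\Psi .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-Psi}
If $s,s'\le t<T_1$ and $\kappa|s-s'|\le K(t)^{-\delta/2}$, then
\[
\|\nabla\Psi_{s,s'}-I\|_\infty\le K(t)^{\delta/8}(\kappa|s-s'|)^{1/3}+2\Big(\exp\Big|C\int_s^{s'}\|\nabla u\|_\infty\Big|-1\Big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-Psi}]
Between the times $s$ and $s'$, \eqref{flow} gives $\|\nabla\Phi_{s,\cdot}-I\|_{C^1}\le K^{-\delta/24}\le\frac12$. With \eqref{poinc} we get $\|\nabla b_s\|_\infty\le C\|\nabla u\|_\infty$. The claim follows from Gronwall's lemma for $\nabla Y$ and the chain rule.
\end{proof}

\subsection{Estimates of the density}

In the next two lemmas we suppose that, for some $T<T_1$,
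\begin{equation}\label{boot}
\|\nabla z(t)\|_{C^\alpha}\le h(t)\qquad\text{for }0<t\le T .
\end{equation}

\begin{lemma}\label{lem-density}
If \eqref{boot} holds, then on $(0,T]$
\begin{gather}
\frac2{3R}\le\vr\le\frac{3R}2,\qquad\|\vr-\bar\vr\|_\infty+\|p-\bar p\|_\infty\le Ce^{-ct},\label{dens}\\
[\vr]_\alpha\le\exp\big(CK^{1+\delta/2}\big),\qquad\|\nabla u\|_\infty\le h+CK^{1+\delta/2}.\label{lip}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-density}]
Let $\ell(t,x)=\log\vr(t,\Psi_{0,t}x)$. We have $p\ge\bar p$ at a maximum point of $\ell(t,\cdot)$, and $p\le\bar p$ at a minimum point. So \eqref{lag}, \eqref{boot} and \eqref{hint} give
\[
|\ell|\le\log R+\nu^{-1}\int_0^T\|F\|_\infty\le\log R+C\kappa^{-\delta/20}.
\]
This is the first part of \eqref{dens}. Since $\vr p'(\vr)\ge c$, any two particles $x,x'$ satisfy
\begin{equation}\label{two}
\partial_t|\ell(t,x)-\ell(t,x')|\le-c|\ell(t,x)-\ell(t,x')|+\nu^{-1}\big|F(t,\Psi_{0,t}x)-F(t,\Psi_{0,t}x')\big| .
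\end{equation}
By \eqref{hint}, the oscillation of $\ell(t,\cdot)$ is at most $Ce^{-ct}$. This completes the proof of \eqref{dens}.

Let $\Gamma(t)=K(t)^{1+\delta/2}+\int_0^t\|\nabla u\|_\infty$. We cut $[0,t]$ into at most $K(t)^{1+\delta/2}$ intervals to which Lemma \ref{lem-Psi} applies. It follows that $\Psi_{0,s}$ and its inverse have Lipschitz constants at most $e^{C\Gamma(t)}$ for $s\le t$. By \eqref{two} and \eqref{hint},
\[
[\ell(t)]_\alpha\le C+Ce^{C\Gamma(t)}\int_0^t[F]_\alpha\le Ce^{C\Gamma(t)} .
\]
Composing with $\Psi_{0,t}^{-1}$, we obtain $[\vr(t)]_\alpha\le e^{C\Gamma(t)}$.

The Littlewood--Paley decomposition gives, for every integer $n\ge1$,
\[
\|\nabla U\|_\infty\le Cn\|p-\bar p\|_\infty+C2^{-\alpha n}[p]_\alpha .
\]
We take $n$ comparable to $\Gamma(t)$ and use \eqref{dens}. This yields
\[
\|\nabla u(t)\|_\infty\le h(t)+C+Ce^{-ct}\Gamma(t).
\]
Integrating in time, we get $\Gamma(t)\le CK(t)^{1+\delta/2}+C\int_0^te^{-cs}\Gamma(s)\,\dd s$. Gronwall's lemma gives $\Gamma\le CK^{1+\delta/2}$, and \eqref{lip} follows.
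\end{proof}

\subsection{Estimates of the velocity}

\begin{lemma}\label{lem-improve}
If \eqref{boot} holds, then $\|\nabla z(t)\|_{C^\alpha}\le\frac12h(t)$ for $0<t\le T$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-improve}]
Fix $t\in(0,T]$, and write $K,\tau,\tau_0$ for the values at time $t$. For $s\in[t-\tau,t]$ let $X_s=\Psi_{t,s}$. Thus the particles are labelled by their positions at the final time, and $X_t$ is the identity.

\textbf{Step 1. The flow is close to the identity.}
Let $0<r\le\tau$. By \eqref{lip} and \eqref{hloc},
\[
\int_{t-r}^t\|\nabla u\|_\infty\le Cr\big(\tau^{-1+3\delta}+K^{1+\delta/2}\big)\le C\big(r^{3\delta}+K^{-\delta/2}r/\tau_0\big).
\]
Since $\kappa\tau_0\le K^{-\delta}$, we also have $K^{\delta/8}(\kappa r)^{1/3}\le K^{-\delta/5}(r/\tau_0)^{1/3}$. Lemma \ref{lem-Psi} therefore gives
\begin{equation}\label{eps}
\|\nabla X_{t-r}-I\|_\infty+r\le C\varepsilon(r),\qquad\varepsilon(r):=K^{-\delta/5}(r/\tau_0)^\delta .
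\end{equation}
In particular the Jacobians of the maps $X_s$ lie between $\frac12$ and $2$.

\textbf{Step 2. Freezing the density.}
Put $\vr_*=\vr(t)$, $\tilde\vr(s)=\vr(s)\circ X_s$ and $\tilde u(s)=u(s)\circ X_s$. For a vector field $v$ and a density $\eta$ let
\[
\mathbb S(v,\eta)=\mu\nabla v+\big((\mu+\lambda)\Div v-p(\eta)+\bar p(t)\big)I .
\]
By \eqref{lag} and the Piola identity,
\[
\vr_*\partial_s\tilde u=\Div\big(\mathbb S(u,\vr)\circ X_s\ \operatorname{cof}\nabla X_s\big)=L\tilde u-\nabla p(\vr_*)+\Div G,
\]
where
\[
G(s)=\mathbb S(u,\vr)\circ X_s\ \operatorname{cof}\nabla X_s-\mathbb S(\tilde u,\vr_*).
\]
Since $\nabla\tilde u=(\nabla u\circ X_s)\nabla X_s$, we have
\[
|G(s)|\le C\|\nabla X_s-I\|_\infty\big(|\nabla u(s)|\circ X_s+|p(\vr_*)-\bar p(t)|\big)+C|\tilde\vr(s)-\vr_*| .
\]
By \eqref{lag}, $\|\tilde\vr(s)-\vr_*\|_Q\le C\int_s^t\|\Div u\|_Q$. Together with \eqref{eps} and \eqref{CZ}, this gives
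\begin{equation}\label{G}
\|G(t-r)\|_Q\le C\varepsilon(r)M,\qquad M:=\sup_{[t-\tau,t]}\big(\|\nabla z\|_\infty+\|p-\bar p\|_Q\big).
\end{equation}

\textbf{Step 3. Duhamel's formula.}
We have $LU(t)=\nabla p(\vr_*)$, and $U(t)$ does not depend on $s$. So $\zeta(s)=\tilde u(s)-U(t)$ solves
\[
\partial_s\zeta=\cA\zeta+\vr_*^{-1}\Div G,\qquad\cA=\vr_*^{-1}L,
\]
with $\zeta(t)=z(t)$. Hence
\[
z(t)=e^{\tau\cA}\zeta(t-\tau)+\int_0^\tau e^{r\cA}\vr_*^{-1}\Div G(t-r)\,\dd r .
\]
We apply Lemma \ref{lem-semigroup}. Since $(\alpha+3/Q)/2=\delta/20$, the gradient of the integral is bounded in $C^\alpha$ by
\[
CM\int_0^{\tau_0}r^{-1-\delta/20}\varepsilon(r)\,\dd r\le CMK^{-\delta/5}\tau_0^{-\delta/20}\le CM\kappa^{-\delta/10}.
\]
Thus, for $a=q$ and for $a=2$,
\begin{equation}\label{key}
\|\nabla z(t)\|_{C^\alpha}\le C\tau^{-(1+\alpha+3/a)/2}\big(\|u(t-\tau)\|_a+\|U(t)\|_a\big)+C\kappa^{-\delta/10}M .
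\end{equation}

\textbf{Step 4. Comparison with $h$.}
Interpolating \eqref{small} with the bound $\|p\|_\infty\le C$, we get $\|p-\bar p\|_Q\le C\kappa^{\delta/Q}e^{-c_1s}$ at all times $s<T_1$. For $s<t_1$ this is trivial. With \eqref{boot} and \eqref{hloc},
\[
\kappa^{-\delta/10}M\le C\big(\kappa^{-\delta/10}+\kappa^{\delta/Q-\delta/20}\big)h(t).
\]
Both exponents are negative. So the last term in \eqref{key} is at most $h(t)/4$ for large $\kappa$.

If $t\le2t_1$ we take $a=q$. By Lemma \ref{lem-MV}, \eqref{CZ} and \eqref{delta}, the first term in \eqref{key} is at most
\[
C\tau^{-1+4\delta-\alpha/2}\le C\tau^{\delta/2}h(t)\le C\kappa^{-\delta/2}h(t).
\]
If $t>2t_1$ we take $a=2$. Now $\tau=\tau_0$ and $t-\tau\ge t_1$. By \eqref{small} and $\delta\le\frac1{32}$, the first term is at most
\[
CK^{(1+\delta)(5/4+\alpha/2)}\kappa^{-3/2+\delta/2}e^{-c_0t/2}\le C\kappa^{-1/8}(1+t)^2e^{-c_0t/2}\le C\kappa^{-1/8+\delta/20}h(t).
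\]
In both cases it is at most $h(t)/4$ for large $\kappa$.
\end{proof}

\subsection{Global existence}

\begin{proof}[Proof of Theorem \ref{thm}]
The event $\Omega_1\cap\Omega_2$ has probability at least $1-C\kappa^{-\delta}$. Fix an outcome in it. The function $\|\nabla z(t)\|_{C^\alpha}$ is continuous on $[0,T_1)$. The function $h$ is positive and continuous on $(0,\infty)$, and it tends to infinity at $0$. So \eqref{boot} holds for small $T$. By Lemma \ref{lem-improve} and continuity, it holds for every $T<T_1$.

By \eqref{dens} the density stays in $[\frac2{3R},\frac{3R}2]$ on $[0,T_1)$. Hence $T_1=T^*$. If $T^*$ were finite, then \eqref{dens}, \eqref{lip} and \eqref{poinc} would contradict Proposition \ref{prop-local}. This proves (i) and (ii).

Finally, the Sobolev embedding, \eqref{poinc} and \eqref{CZ} give
\[
\|u\|_\infty\le C\|\nabla u\|_Q\le C\big(h+\|p-\bar p\|_\infty\big).
\]
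For $t\ge1$ we have $h(t)\le Ce^{-c_1t}$. So (iii) follows from \eqref{dens}.
\end{proof}

\appendix

\section{Some estimates for the Lam\'e semigroup}

Let $\vr_*$ be measurable, with $(2R)^{-1}\le\vr_*\le2R$. The operator $\cA=\vr_*^{-1}L$, with domain $H^2$, is self-adjoint and nonpositive in $L^2(\vr_*\dd x)$. Estimates of the following kind can be found in \cite{Xu}. We include a proof, since it matters that the constants involve no regularity of $\vr_*$.

\begin{lemma}\label{lem-semigroup}
Let $2\le a<\infty$ and $0<\alpha<1$. For $0<r\le1$,
\begin{align*}
\|\nabla e^{r\cA}f\|_{C^\alpha}&\le Cr^{-(1+\alpha+3/a)/2}\|f\|_a,\\
\|\nabla e^{r\cA}\vr_*^{-1}\Div G\|_{C^\alpha}&\le Cr^{-1-(\alpha+3/a)/2}\|G\|_a,
\end{align*}
where $C$ depends only on $\mu,\lambda,R,a,\alpha$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-semigroup}]
Let $\xi\in\mathbb C$ with $|\xi|\ge1$ and $|\arg\xi|\le3\pi/4$, and put $d=|\xi|^{-1/2}$. For $f\in L^\infty$ let $v$ solve $\xi\vr_*v-Lv=\vr_*f$. Fix $x_0$ and let $\omega=\exp(-\varepsilon\operatorname{dist}(\cdot,x_0)/d)$. Testing the equation with $\omega^2$ times the complex conjugate of $v$ gives
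\[
|\xi|\,\|\omega v\|_2^2+\|\omega\nabla v\|_2^2\le C\|\omega f\|_2\|\omega v\|_2+C\varepsilon d^{-1}\|\omega v\|_2\|\omega\nabla v\|_2 .
\]
For a small fixed $\varepsilon$ we deduce that $|\xi|\,\|\omega v\|_2\le C\|\omega f\|_2\le Cd^{3/2}\|f\|_\infty$. By the equation, $\|\omega Lv\|_2$ obeys the same bound. The interior $H^2$ estimate for $L$ and the embedding $H^2\subset L^\infty$ on the ball $B=B(x_0,d)$ now give
\[
|v(x_0)|\le Cd^{-3/2}\big(\|v\|_{L^2(B)}+d^2\|Lv\|_{L^2(B)}\big)\le C|\xi|^{-1}\|f\|_\infty .
\]
So $\|(\xi-\cA)^{-1}\|\le C/|\xi|$ on $L^\infty$. The same bound holds on $L^2$ by self-adjointness. By interpolation and duality it holds on $L^b$ for all $1<b<\infty$.

The Dunford integral then yields $\|e^{r\cA}f\|_b+r\|\cA e^{r\cA}f\|_b\le C\|f\|_b$. By the Calder\'on--Zygmund estimate for $L$ and interpolation,
\begin{equation}\label{sg}
\|e^{r\cA}f\|_{W^{n,b}}\le Cr^{-n/2}\|f\|_b,\qquad n=0,1,2 .
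\end{equation}
By the Gagliardo--Nirenberg inequalities, $e^{r\cA}$ maps $L^a$ to $L^b$, for $b\ge a$, with norm at most $Cr^{-\frac32(1/a-1/b)}$. If $b>3/(1-\alpha)$, it also maps $L^b$ to $C^{1,\alpha}$ with norm at most $Cr^{-(1+\alpha+3/b)/2}$. Composing the two proves the first estimate.

For the second, note that
\[
\int\vr_*f\cdot e^{r\cA}\vr_*^{-1}\Div G=-\int G:\nabla e^{r\cA}f .
\]
So \eqref{sg}, with $n=1$ and $b=a/(a-1)$, gives $\|e^{r\cA}\vr_*^{-1}\Div G\|_a\le Cr^{-1/2}\|G\|_a$. We compose this with the first estimate.
\end{proof}

\section{Stochastic preliminaries}\label{app-stoch}

We use the following facts from Kunita \cite[Chapters 3 and 4]{Kun}. The Stratonovich flow of finitely many smooth divergence-free fields on $\T^3$ consists of smooth volume-preserving diffeomorphisms. It has stationary increments, and the It\^o--Wentzell formula applies to it. For $\kappa=1$, all $n$ and all $b\ge2$,
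\begin{equation}\label{kun}
\mathbb E\|\nabla\Phi_{0,s}-\nabla\Phi_{0,s'}\|_{W^{n,b}}^b\le C_{n,b}|s-s'|^{b/2},\qquad s,s'\in[0,2].
\end{equation}

\begin{lemma}\label{lem-flow}
The estimate \eqref{flow} holds for all $t\ge0$ with probability at least $1-C\kappa^{-1}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-flow}]
By Brownian scaling, $(\Phi_{s/\kappa,s'/\kappa})$ has the law of the flow with intensity one. So the random variables
\[
N_n=\sup_{s\ne s'\in[n,n+2]}\frac{\|\nabla\Phi_{s/\kappa,s'/\kappa}-I\|_{C^1}}{|s-s'|^{1/3}},\qquad n=0,1,2,\dots,
\]
have a common law, which does not depend on $\kappa$. We have
\[
\nabla\Phi_{s,s'}-I=\big[(\nabla\Phi_{0,s'}-\nabla\Phi_{0,s})(\nabla\Phi_{0,s})^{-1}\big]\circ\Phi_{0,s}^{-1},
\]
and $(\nabla\Phi_{0,s})^{-1}$ is a polynomial in $\nabla\Phi_{0,s}$ because the determinant is one. By \eqref{kun}, the Sobolev embedding and Kolmogorov's continuity theorem, $N_0$ has finite moments of all orders. Therefore
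\[
\sum_{n\ge0}\mathbb P\big(N_n>(\kappa+n)^{\delta/8}\big)\le C\sum_{n\ge0}(\kappa+n)^{-2}\le C\kappa^{-1}.
\]
For $s,s'\le t$ with $\kappa|s-s'|\le1$ we take $n=\lfloor\kappa\min\{s,s'\}\rfloor$. Then $\kappa+n\le K(t)$, which gives \eqref{flow}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-local}]
Put $\hat\vr=\vr\circ\Phi_{0,t}$ and $\hat u=u\circ\Phi_{0,t}$. Let $\hat\nabla=(\nabla\Phi_{0,t})^{-T}\nabla$, and let $\hat L$ be the operator $L$ built from $\hat\nabla$. By the It\^o--Wentzell formula, \eqref{sys} is equivalent to the random PDE
\begin{equation}\label{pull}
\partial_t\hat\vr+\hat u\cdot\hat\nabla\hat\vr=-\hat\vr\,\hat\nabla\cdot\hat u,\qquad
\partial_t\hat u-\hat\vr^{-1}\hat L\hat u=-\hat u\cdot\hat\nabla\hat u-\hat\vr^{-1}\hat\nabla p(\hat\vr).
\end{equation}
This is a transport equation coupled with a strongly parabolic system. The coefficients are adapted, smooth in $x$ and continuous in $t$. The usual iteration in $H^3$ involves no time derivative of the coefficients, and higher regularity propagates. It gives a unique maximal smooth solution for each path. The solution depends measurably and causally on the coefficients, so it is adapted and $T^*$ is a stopping time. If $T^*<\infty$, then $\|(\hat\vr,\hat u)\|_{H^3}+\|1/\hat\vr\|_\infty$ is unbounded as $t\uparrow T^*$.

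Suppose that $T^*<\infty$ and that the norms in the proposition stay bounded. By the first equation in \eqref{pull}, $\hat\vr$ is then H\"older continuous in $(t,x)$ up to $T^*$. So the principal coefficients of the second equation are uniformly continuous, and maximal $L^b$ regularity \cite{DHP} applies to it for every $1<b<\infty$. We show by induction on $n\ge1$ that
\[
\nabla^n\hat\vr\in L^\infty(0,T^*;L^b),\qquad\nabla^{n+1}\hat u\in L^b(0,T^*;L^b)\qquad\text{for all }b<\infty .
\]
Differentiate the second equation $n-1$ times and the first one $n$ times. Each term on the right either is linear in $\nabla^n\hat\vr$ or $\nabla^{n+1}\hat u$ with a bounded coefficient, or is a product of factors controlled at earlier steps. Thus, with constants depending on the path,
\[
\int_0^t\|\nabla^{n+1}\hat u\|_b^b\le C+C\int_0^t\|\nabla^n\hat\vr\|_b^b,\qquad
\|\nabla^n\hat\vr(t)\|_b^b\le C+C\int_0^t\big(\|\nabla^n\hat\vr\|_b^b+\|\nabla^{n+1}\hat u\|_b^b\big).
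\]
Gronwall's lemma closes the induction. By \eqref{pull}, all Sobolev norms of $(\hat\vr,\hat u)$ are then bounded on $[0,T^*)$. This is a contradiction.
\end{proof}

\end{document}
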